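\documentclass{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\ad}{Ad}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\val}{val}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
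\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\Zbar}{\overline{\mathbb{Z}}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bs}{\mathbf{s}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\rhobar}{\overline{\rho}}
\newcommand{\ctimes}{\mathbin{\widehat{\otimes}}}

\title{Modularity of $\PGL_2(k)$-representations over totally real fields, for every finite field $k$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every absolutely irreducible, totally odd representation $\Gal(\overline{K}/K) \to \PGL_2(k)$, with $K$ totally real and $k$ any finite field, arises from a Hilbert modular form. This is Serre's modularity conjecture over totally real fields. Allen, Khare and Thorne obtained it for certain representations with $|k| \leq 9$. We show that a counterexample would generate a family of non-automorphic compatible systems obeying a trace formula, and we exclude such a family by a parity argument.
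\end{abstract}

\tableofcontents

\section{Introduction}

Fix a totally real number field $K$ and a finite field $k$ of characteristic $p$. A continuous representation
\[ \rhobar : G_K \to \GL_2(k) \]
is of \emph{$S$-type} when it is absolutely irreducible and its determinant is $-1$ on all complex conjugations. A projective representation
\[ \sigma : G_K \to \PGL_2(k) \]
is of $S$-type when it is absolutely irreducible and, if $p$ is odd, kills no complex conjugation. Serre's conjecture \cite{Ser87}, as extended to totally real fields in \cite{BDJ10}, predicts that all such representations are automorphic, meaning that they come from Hilbert eigenforms of parallel weight 2 (see \S\ref{subsec_automorphy}).

Earlier results restrict either $K$ or $k$. The conjecture for $K = \Q$ is the theorem of Khare and Wintenberger \cite{KW09}, completed by Kisin \cite{Kis09b}, and Dieulefait and Pacetti have recently treated $K = \Q(\sqrt{13})$ \cite{DP26}. For arbitrary $K$ there is the following theorem of Allen, Khare and Thorne, which builds on work of Langlands, Tunnell, Shepherd-Barron, Taylor, Manoharmayum and Ellenberg. In it $\Delta : \PGL_2(k) \to k^\times/(k^\times)^2$ is the determinant.

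\begin{theorem}[{\cite[Theorem 1.2]{AKT21}}]\label{introthm_known}
A representation $\sigma : G_K \to \PGL_2(k)$ of $S$-type is automorphic in each of these cases:
\begin{enumerate}
\item $|k| \leq 4$;
\item $|k| = 5$, $[K(\zeta_5):K] = 4$, and $\Delta \circ \sigma$ has the same sign at all real places;
\item $|k| = 7$ with $\Delta \circ \sigma$ totally odd, or $|k| = 9$ with $\Delta \circ \sigma$ totally even.
\end{enumerate}
\end{theorem}

We remove the conditions on $k$, on $K$ and on the signs.

\begin{theorem}\label{introthm_main}
Let $K$ be any totally real number field and let $k$ be any finite field. Then every representation $\sigma : G_K \to \PGL_2(k)$ of $S$-type is automorphic, and so is every representation $\rhobar : G_K \to \GL_2(k)$ of $S$-type.
\end{theorem}

The theorem includes characteristic 2, as well as the exceptional representations in characteristic 5 which are set aside in \cite{AKT21}.

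The proof does not look for rational points on twisted modular varieties, and it involves no induction on the weight or the level. Its starting point is familiar: by the methods of Taylor \cite{Tay02} and Khare--Wintenberger, $\rhobar$ lifts to a compatible system that becomes automorphic over a finite totally real extension. Suppose that this system is not itself automorphic. After some reductions we obtain an extension $F'/F$ of totally real fields, and we consider \emph{all} the compatible systems over $F$ that are automorphic over $F'$ but not over $F$, subject to one local condition. Let $\Theta_n(f)$ be the sum of the traces of a Hecke operator $f$ on those systems that have weight $2n+2$ at one fixed real place and weight 2 at the others. We then argue in three steps.

\begin{itemize}
\item For almost every place $v$ of $F$, the family is closed under $v$-adic congruences. Using a patched module, we deduce that $\Theta_n(f)$ is the integral of the character of $\Sym^{2n} \otimes \det^{-n}$ against a bounded $v$-adic measure on $\PGL_2(F_v)$.
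\item The numbers $\Theta_n(f)$ lie in $F$ and their heights grow slowly. The product formula then forces these measures to be carried by finitely many conjugacy classes of $\PGL_2(F)$. Thus the family satisfies a trace formula of Selberg's shape, with unknown coefficients in place of the volumes.
\item A conjugacy class determines a quadratic extension of $F$, and its orbital integrals acquire a factor 2 where that extension ramifies. By considering a trace of almost minimal 2-adic valuation we find a member of the family that is dihedral modulo 2. Allen's theorem \cite{All14} shows that this member is automorphic, which is a contradiction.
\end{itemize}

Several of the tools are borrowed. The local condition is a `good dihedral prime' in the sense of \cite{KW09}. In the first step we count multiplicities as in \cite{Kis09c, GK14}, we use the patched modules of \cite{CEGGPS16}, and we use congruences between types that come from \cite{SW01, Sch18, EP20}. The question of which local components are realized globally was studied, for unitary groups, by Calegari, Emerton and Gee \cite{CEG18}. Our measure is a Hattori--Stallings trace (see \cite{Bas76}). The second step is a form of the rationality criterion of Borel, Dwork, P\'olya and Bertrandias \cite[Ch.~5]{Ami75}. The factor 2 in the third step is the one familiar from genus theory and from the work of Labesse and Langlands \cite{LL79}.

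\begin{remark}
Theorem \ref{introthm_main} supplies the modularity hypothesis in the known results on the refined conjecture. For example, if $p \geq 7$ and $\rhobar|_{G_{K(\zeta_p)}}$ is absolutely irreducible, then by \cite{GK14, GLS15} the representation $\rhobar$ is modular of exactly the predicted Serre weights. We prove nothing about base fields that are not totally real. Over such fields one does not expect enough lifts to characteristic 0 for our argument to begin.
\end{remark}

The paper is arranged as follows. In \S\ref{sec_lifting} we recall what we need about lifts and their automorphy, mostly in weight 0. In \S\ref{sec_higher} we extend part of this to higher weight. The trace formula is proved in \S\ref{sec_trace}, and the parity argument is given in \S\ref{sec_descent}. We deduce Theorem \ref{introthm_main} in \S\ref{sec_odd} for odd $p$ and in \S\ref{sec_two} for $p = 2$.

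\subsection{Notation}

For a field $K$ we write $G_K$ for its absolute Galois group. All Galois representations are continuous. At a finite place $v$ of a number field $K$ we have the completion $K_v$, its ring of integers $\cO_v$, a uniformizer $\varpi_v$, the residue field $k(v)$ of order $q_v$, and a geometric Frobenius element $\Frob_v$. We put $\bG_v = \PGL_2(K_v)$ and $U_v = \PGL_2(\cO_v)$, and $I_v \subset U_v$ is the upper triangular Iwahori subgroup. Quadratic characters are allowed to be trivial, and `unramified outside $\Sigma$' imposes no condition at infinity. The cyclotomic character $\epsilon$ has Hodge--Tate weight $-1$.

When a prime $p$ is understood, $\cO$ is the ring of integers of a finite extension of $\Q_p$, with uniformizer $\varpi$ and residue field $\F$. We enlarge it when necessary. A solvable extension is a finite Galois extension with solvable group. We often use the fact that a totally real field has solvable totally real extensions that are linearly disjoint from a given finite extension and have prescribed Galois completions at finitely many finite places \cite[Lemma 4.1.2]{CHT08}.

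\section{Lifts of weight 0}\label{sec_lifting}

Throughout this section $K$ is a totally real field.

\subsection{Automorphy and potential automorphy}\label{subsec_automorphy}

For $n \geq 0$ let $V_n = \Sym^{2n} \otimes \det^{-n}$, a self-dual representation of $\PGL_2$. A \emph{weight} is a tuple $\lambda = (\lambda_\kappa)$ of non-negative integers indexed by the embeddings of $K$, and $V_\lambda = \otimes_\kappa V_{\lambda_\kappa}$. A cuspidal automorphic representation $\pi$ of $\GL_2(\A_K)$ has weight $\lambda$ if each $\pi_\kappa$ is the discrete series representation with the central and infinitesimal characters of $V_{\lambda_\kappa}$. So weight 0 corresponds to classical parallel weight 2.

Given $\iota : \Qbar_p \cong \bbC$, there is an associated irreducible representation $r_\iota(\pi) : G_K \to \GL_2(\Qbar_p)$. It has weight $\lambda$, by which we mean that it is de Rham with Hodge--Tate weights $\{-\lambda_\kappa, \lambda_\kappa + 1\}$ at $\iota^{-1}\kappa$. At every finite place $v$, its Weil--Deligne representation is pure and corresponds to $\pi_v$ under the Tate-normalized local Langlands correspondence. In particular $\pi_v$ is tempered. See \cite{Bla06, Ski09} and the references there.

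A $p$-adic representation is \emph{automorphic} if it is isomorphic to some $r_\iota(\pi)$. An irreducible linear or projective representation in characteristic $p$ is automorphic if, over $\overline{\F}_p$, it comes from the reduction of some $r_\iota(\pi)$ with $\pi$ of weight 0. This is the definition of \cite{AKT21}. Allowing all weights gives the same notion, because a small open subgroup acts trivially on the reduction of $V_\lambda$. If $L/K$ is solvable and totally real, then a $p$-adic representation of $G_K$ is automorphic if and only if its restriction to $G_L$ is \cite{Lan80}.

We call $\rho : G_K \to \GL_2(\Qbar_p)$ \emph{potentially automorphic} if $\rho|_{G_L}$ is automorphic for some finite totally real Galois extension $L/K$. The argument with Brauer's theorem in \cite{Die04} and \cite[proof of Theorem 5.5.1]{BLGGT14} places such a $\rho$ in a strictly pure compatible system. We can therefore write $\rho = r_\iota(\pi)$, where $\pi = \otimes'_v \pi_v$ is an irreducible admissible representation of $\GL_2(\A_K)$ which has Galois representations $r_{\iota'}(\pi)$, for all primes $\ell$ and all $\iota' : \Qbar_\ell \cong \bbC$, with the properties listed above. We call $\pi$ potentially automorphic too, and say that it is automorphic over an extension $M$ if one, hence every, $r_{\iota'}(\pi)|_{G_M}$ is automorphic. The group $\Aut(\bbC)$ acts on the set of such $\pi$ through its action on the isomorphisms $\iota'$.

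If a potentially automorphic $\rho$ becomes reducible over some finite extension, then it is automorphic. Indeed, since its Hodge--Tate weights are distinct, it is then induced from an algebraic Hecke character of a quadratic extension.

\subsection{Components of lifting rings}\label{subsec_components}

Let $\rhobar : G_K \to \GL_2(\F)$ be of $S$-type. Fix a totally odd lift $\psi$ of $\det \rhobar$ such that $\psi\epsilon$ has finite order. All lifts will have determinant $\psi$, and $\psi = \epsilon^{-1}$ except in \S\ref{sec_odd}. Let $R_v$ be the universal lifting ring of $\rhobar|_{G_{K_v}}$.

If $v \nmid p$, a \emph{component} at $v$ is a geometrically irreducible component of $\Spec R_v[1/p]$. By convention it has weight 0. If $v | p$, a component of weight $\lambda_v$ is a geometrically irreducible component of the generic fibre of one of Kisin's potentially semistable quotients of $R_v$ of weight $\lambda_v$ \cite{Kis08}. A component $c$ defines an $\cO$-flat quotient domain $R_v^c$ of $R_v$, whose relative dimension is 3 if $v \nmid p$ and $3 + [K_v : \Q_p]$ if $v | p$. The inertial type is constant on a component, and there are finitely many components of given weight and type. Restriction to a finite extension of $K_v$ maps each component into a component.

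Suppose that $p > 2$ and $\psi = \epsilon^{-1}$. A closed point $x$ of a component $c$ determines an irreducible representation $\pi_x$ of $\bG_v$. The points at which $\pi_x$ is generic are dense in $c$ and include all pure points. Each of them is a regular point of $c$ and lies on no other component \cite[\S 1.2]{All16}. For such $x$ the restriction $\pi_x|_{U_v}$ depends only on $c$, since it is determined by the inertial type and the rank of the monodromy operator. For a smooth finite-dimensional representation $\tau$ of $U_v$ we put
\[ \langle \tau, c \rangle = \dim (\tau \otimes \pi_x)^{U_v}. \]

A lift of weight 0 at a place $v | p$ is \emph{ordinary} if it has a potentially unramified subrepresentation of dimension one. This property is insensitive to finite extension of $K_v$, and holds at all points of a component or at none. A non-ordinary lift of weight 0 is potentially crystalline, and a lift of supercuspidal type is non-ordinary. If $p > 2$ and $\rhobar|_{G_{K_v}}$ is trivial, then the non-ordinary crystalline lifts of weight 0 form a single component (\cite[Corollary 2.5.16]{Kis09a}, \cite[Proposition 2.3]{Gee06}).

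Let $T$ be a finite set of finite places containing those above $p$ and those where $\rhobar$ or $\psi$ ramifies. Let $R_T$ be the universal ring for deformations unramified outside $T$. A choice of universal lift makes it an algebra over $R_T^{\mathrm{loc}} = \widehat{\otimes}_{v \in T} R_v$. If $p > 2$ and $\rhobar|_{G_{K(\zeta_p)}}$ is absolutely irreducible, then for some $h$ there is a presentation
\begin{equation}\label{eqn_presentation}
R_T \cong R_T^{\mathrm{loc}}[[X_1, \dots, X_h]]/(\phi_1, \dots, \phi_{h+d}), \qquad d = 3|T| + [K : \Q].
\end{equation}
This is the presentation of \cite[\S 4.1]{Kis07}, with the $4|T| - 1$ framing variables set to zero.

For a tuple $c = (c_v)_{v \in T}$ of components, $\widehat{\otimes}_v R_v^{c_v}$ is a domain of relative dimension $d$. Let $R(c)$ be the corresponding quotient of $R_T$. Then \eqref{eqn_presentation} gives $\dim R(c) \geq 1$. We call $c$ \emph{automorphic} if $R(c)$ has an automorphic $\Qbar_p$-point.

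\subsection{Existence and automorphy of lifts}

We quote three theorems.

\begin{theorem}\label{thm_lifts}
Let $c$ be a tuple of components of weight 0.
\begin{enumerate}
\item If $p \geq 7$ and $\rhobar|_{G_{K(\zeta_p)}}$ is absolutely irreducible, then $R(c)$ is finite over $\cO$ and has a $\Qbar_p$-point.
\item If $p = 2$ and $\rhobar$ has non-solvable image, then $R(c)$ has a $\Qbar_2$-point.
\end{enumerate}
\end{theorem}
\begin{proof}
For (1) see \cite[\S\S 6--7]{Sno09} or \cite{EGPZ26}. Part (2) is a case of \cite[Theorem 4.2.1]{EGPZ26}.
\end{proof}

\begin{theorem}[{\cite[Theorem 1.1]{KT17}}]\label{thm_ALT}
Let $p > 2$, and let $\rho : G_K \to \GL_2(\Qbar_p)$ be finitely ramified and of weight 0. If $\rhobar$ is automorphic and $\rhobar|_{G_{K(\zeta_p)}}$ is irreducible, then $\rho$ is automorphic.
\end{theorem}

\begin{theorem}\label{thm_ALT2}
Let $\rho : G_K \to \GL_2(\Qbar_2)$ be finitely ramified, of weight 0 and of determinant $\epsilon^{-1}$, with $\rhobar$ irreducible. Then $\rho$ is automorphic in each of the following cases.
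\begin{enumerate}
\item $\rho$ is ordinary at all $v | 2$, and $\rhobar$ is induced from a quadratic extension in which some place above 2 does not split.
\item $\rho$ is ordinary at all $v | 2$, and $\rhobar$ has non-solvable image and an automorphic lift of weight 0 that is ordinary at all $v | 2$.
\item $\rho$ is non-ordinary at all $v | 2$, and $\rhobar$ is automorphic with non-solvable image.
\end{enumerate}
\end{theorem}
\begin{proof}
Case (1) is contained in the main theorem of \cite{All14}, and case (2) in the more general form of that theorem proved in \cite[\S 5]{All14}. Case (3) is contained in \cite[Theorem 3.3.5]{Kis09b}.
\end{proof}

\section{Lifts of higher weight}\label{sec_higher}

In higher weight we do not know that every component contains an automorphic point. We show here that the components which do are determined locally, in a sense that suffices for us.

Call a pair $(K, \rhobar)$ \emph{allowable} if $p \geq 7$, the field $K$ is totally real of even degree, $[K(\zeta_p) : K] > 2$, $\det \rhobar = \overline{\epsilon}^{-1}$, and $\rhobar|_{G_{K(\zeta_p)}}$ is absolutely irreducible. In this section $(K, \rhobar)$ is allowable and $\rhobar$ is automorphic. Auxiliary extensions of $K$ are always chosen linearly disjoint from the splitting field of $\rhobar$, so that they remain allowable. By Theorems \ref{thm_lifts} and \ref{thm_ALT}, every tuple of weight 0 is automorphic. Components of weight 0 exist at every place, since an automorphic lift of weight 0 can be twisted to have determinant $\epsilon^{-1}$.

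\subsection{Patching}

Fix $T$ as in \S\ref{subsec_components} and put $U_T = \prod_{v \in T} U_v$. Let $D$ be the quaternion algebra over $K$ ramified exactly at the infinite places. For a finitely generated $\cO$-module $W$ with a continuous action of $U_T$, let $H(W)$ be the space of $W$-valued algebraic modular forms on $D^\times/K^\times$ of level $\prod_v U_v$, localized at the maximal ideal attached to $\rhobar$.

The group $D^\times/K^\times$ has no element of order $p$, because $[K(\zeta_p) : K] > 2$. Hence $H$ is an exact functor, with values in $R_T$-modules. If $W$ is a lattice in $V_\lambda \otimes \tau$, with $\tau = \otimes_{v \in T} \tau_v$ smooth, then $H(W)$ is free over $\cO$ and
\begin{equation}\label{eqn_classical}
H(W) \otimes \Qbar_p \cong \bigoplus_\pi \, (\tau \otimes \iota^{-1}\pi_T)^{U_T},
\end{equation}
where $r_\iota(\pi)$ runs over the automorphic points of $R_T$ of weight $\lambda$. We write $\langle \tau, c \rangle = \prod_v \langle \tau_v, c_v \rangle$.

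\begin{proposition}\label{prop_patching}
There are a ring $R_\infty = R_T^{\mathrm{loc}}[[x_1, \dots, x_g]]$ and an exact functor $W \mapsto M(W)$, with values in finitely generated $R_\infty$-modules, with the following properties.
\begin{enumerate}
\item Let $W$ be a lattice in $V_\lambda \otimes \tau$. Then $M(W)$ is $\cO$-flat, and it is a maximal Cohen--Macaulay module over the reduced quotient of $R_\infty$ defined by the automorphic tuples $c$ of weight $\lambda$ with $\langle \tau, c \rangle \neq 0$. Its generic rank on such a $c$ is $\langle \tau, c \rangle$.
\item If $c$ is automorphic, then $R(c)$ is finite over $\cO$ and all its $\Qbar_p$-points are automorphic.
\item Fix $w | p$ and a lattice $W^w$ as in (1) for $U_{T - \{w\}}$. There is a compact $R_\infty$-module $M_\infty$ with a commuting action of $\bG_w$, projective over $\cO[[U_w]]$, such that $M(W_w \otimes W^w) = M_\infty \otimes_{\cO[[U_w]]} W_w$ functorially in $W_w$. If $W_w$ is a lattice in $V_{\lambda_w} \otimes (\eta \circ \det)$, with $\eta$ quadratic, then the standard spherical Hecke operator acts on $M(W_w \otimes W^w)[1/p]$ as the trace of $\Frob_w$ on the $\eta$-twist of the universal Weil--Deligne representation.
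\end{enumerate}
\end{proposition}
\begin{proof}
This is the Taylor--Wiles--Kisin construction, in the form given in \cite[\S\S 2, 4]{CEGGPS16}. For quaternion algebras see \cite[\S 9]{Sch18} and \cite[\S 6]{DL21}. We recall how the stated properties follow from it.

Patching the functors $H$ at Taylor--Wiles levels gives $M$ and $M_\infty$. It also gives a power series ring $S_\infty$ over $\cO$ in $g + d$ variables, with augmentation ideal $\mathfrak{a}$, a map $S_\infty \to R_\infty$, and a surjection $R_\infty/\mathfrak{a} \to R_T$. We have $M(W)/\mathfrak{a} = H(W)$, and $M(W)$ is finite free over $S_\infty$ when $W$ is free over $\cO$.

At each finite level, local-global compatibility shows that $R_T^{\mathrm{loc}}$ acts through the reduced quotient defined by the tuples of weight $\lambda$ with $\langle \tau, c \rangle \neq 0$. It also gives the identity for the Hecke operator in (3), after a fixed denominator is cleared. Both statements pass to the limit. Comparing dimensions, we see that $M(W)$ is maximal Cohen--Macaulay and is supported on a union of components.

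Each component of the support is finite and surjective over $\Spec S_\infty$. It therefore has a $\Qbar_p$-point above $\mathfrak{a}$, and any such point is automorphic by \eqref{eqn_classical}. An automorphic point is pure, hence regular, so $M(W)$ is free there, and \eqref{eqn_classical} gives the rank. Conversely, an automorphic point of a tuple $c$ with $\langle \tau, c \rangle \neq 0$ is in the support and lies on no other component, so $c$ is in the support. This proves (1) and (2).
\end{proof}

The next lemma is the usual Khare--Wintenberger argument.

\begin{lemma}\label{lem_base_change}
Let $c$ be a tuple over $K$ and let $L/K$ be a solvable totally real extension such that $(L, \rhobar|_{G_L})$ is allowable. If restriction maps $c$ into an automorphic tuple $c'$ over $L$, then $c$ is automorphic.
\end{lemma}
\begin{proof}
The reduced quotient of $R(c)$ is finite over $R(c')$ \cite[Lemma 1.2.3]{BLGGT14}, hence over $\cO$. As its dimension is at least one, it has a $\Qbar_p$-point. This point is automorphic over $L$ by Proposition \ref{prop_patching}(2), and so over $K$.
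\end{proof}

\subsection{Realizable components}

A component at $v$ is \emph{realizable over $K$} if it contains the restriction of an automorphic lift of $\rhobar$. We put no condition on the ramification of this lift. All components of weight 0 are realizable.

Let $e(c)$ be the Hilbert--Samuel multiplicity of $R_v^c/\varpi$. For each pair $(\lambda_v, \tau_v)$ fix a virtual smooth representation $\tau'_v$ of $U_v$ in characteristic 0 with the same semisimplified reduction as $V_{\lambda_v} \otimes \tau_v$. One exists because the decomposition map of a finite group is surjective. We take $\tau'_v = \tau_v$ in weight 0. Put
\[ \mu_v(\lambda_v, \tau_v) = \sum_{c \text{ of weight } 0} \langle \tau'_v, c \rangle \, e(c), \qquad
\beta_v(\lambda_v, \tau_v) = \sum_{\substack{c \text{ of weight } \lambda_v \\ \text{realizable}}} \langle \tau_v, c \rangle \, e(c). \]
The first number is defined purely locally. The two agree in weight 0.

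\begin{proposition}\label{prop_product}
Every tuple of realizable components is automorphic, and $\beta_v(\lambda_v, \tau_v) = \mu_v(\lambda_v, \tau_v)$ for all $v$, $\lambda_v$ and $\tau_v$.
\end{proposition}
\begin{proof}
Let $W$ be a lattice in $V_\lambda \otimes \tau$. By exactness, the Hilbert--Samuel multiplicity of $M(W)/\varpi$ is an additive function of the class of $W/\varpi$. Compute it by Proposition \ref{prop_patching}(1), first for $V_\lambda \otimes \tau$ and then for $\otimes_v \tau'_v$. Multiplicities multiply in completed tensor products \cite[\S 1.3]{Kis09c} and all tuples of weight 0 are automorphic, so we find
\begin{equation}\label{eqn_count}
\sum_{\substack{c \text{ of weight } \lambda \\ \text{automorphic}}} \ \prod_{v \in T} \langle \tau_v, c_v \rangle \, e(c_v) = \prod_{v \in T} \mu_v(\lambda_v, \tau_v).
\end{equation}
The left side is at most $\prod_v \beta_v$. It is therefore enough to prove that $\beta_w \leq \mu_w$ for each $w | p$. Indeed, the left side must then equal $\prod_v \beta_v$, which gives the first assertion. The second follows on choosing data of weight 0, with $\mu_v > 0$, at all places but one.

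Fix $w$, $\lambda_w$ and $\tau_w$. Let $c_1, \dots, c_m$ be the components contributing to $\beta_w$, and let $\rho_i$ be an automorphic lift realizing $c_i$. Choose $h_i \in R_w$ with $h_i(\rho_i) \neq 0$ which vanishes on every component $c \neq c_i$ of weight $\lambda_w$ with $\langle \tau_w, c \rangle \neq 0$. Choose $N \geq 1$ such that no $h_i(\rho_i)$ is divisible by $p^N$.

Enlarge $T$ so that all the $\rho_i$ are unramified outside it. Since $\mu_w$ is local, we may replace $K$ by a solvable extension in which $w$ splits completely, and $w$ by one place above it. We can thus assume that for each $u \in T$ prime to $p$ we have $q_u \equiv 1 \bmod p^N$, and that each $\rho_i$ is unipotently ramified at $u$.

For $u \in T - \{w\}$ we now define an open subgroup $J_u \subset U_u$ and a surjection $\alpha_u : J_u \to \Z/p^N$.
\begin{itemize}
\item If $u \nmid p$, then $J_u = I_u$ and $\alpha_u$ factors through $k(u)^\times$. An irreducible representation of $\bG_u$ that contains a non-trivial character factoring through $\alpha_u$ is a ramified principal series.
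\item If $u | p$, then $J_u$ is the image of $1 + \varpi_u^a M_2(\cO_u)$ for a large integer $a$, and $\alpha_u(1 + \varpi_u^a X) = \xi(\tr YX)$. Here $\xi : \cO_u \to \Z/p^N$ is a surjective homomorphism, and $Y \in M_2(\cO_u)$ has trace zero and irreducible characteristic polynomial modulo $\varpi_u$. A non-trivial character factoring through $\alpha_u$ restricts to an unramified simple stratum on the last congruence subgroup where it is non-trivial. An irreducible representation containing it is therefore supercuspidal \cite[\S\S 13--14]{BH06}.
\end{itemize}
Let $A_u$ be the quotient of $\cO[\Z/p^N]$ by the sum of the group elements, viewed as a $J_u$-module. It is a lattice in the sum of the non-trivial characters, and it surjects onto the trivial module $\cO/p^N$. Put $\tau_u = \Ind_{J_u}^{U_u} A_u[1/p]$ and $J = \prod_{u \neq w} J_u$. Let $W_w$ be a lattice in $V_{\lambda_w} \otimes \tau_w$, and let $\Ind$ denote induction from $J$ to $U_{T - \{w\}}$.

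Fix $i$, and choose the universal lift so that it specializes to $\rho_i$. Let $V^\circ$ be a lattice in the algebraic representation given by the weight of $\rho_i$ away from $w$. Since $a$ is large, $\rho_i$ occurs in $H(W_w \otimes \Ind V^\circ)$ and $J$ acts trivially on $V^\circ/p^N$. The eigenvalue $h_i(\rho_i)$ is not divisible by $p^N$, so $h_i$ does not annihilate $H(W_w \otimes \Ind \cO/p^N)$. This module is a quotient of $H(W_w \otimes \Ind \otimes_u A_u)$. By \eqref{eqn_classical}, the latter module has an automorphic point $\rho'_i$ with $h_i(\rho'_i) \neq 0$. Thus $\rho'_i$ lies on $c_i$ at $w$, and at each $u \neq w$ it lies on a component $c_u$ of weight 0 with $\langle \tau_u, c_u \rangle \neq 0$.

Choose a solvable extension $L/K$ over which, at the places above each $u \neq w$, both $\rhobar$ and the inertial types of all such components $c_u$ become trivial. All the $c_u$ then restrict into the same component. This is the unramified one if $u \nmid p$, and the non-ordinary crystalline one if $u | p$. Lemma \ref{lem_base_change}, applied to the tuple containing $\rho'_i|_{G_L}$, shows that \emph{every} tuple $(c_i, (c_u)_{u \neq w})$ of this kind is automorphic. Hence \eqref{eqn_count} gives
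\[ \Big( \sum_i \langle \tau_w, c_i \rangle \, e(c_i) \Big) \prod_{u \neq w} \mu_u(0, \tau_u) \leq \mu_w(\lambda_w, \tau_w) \prod_{u \neq w} \mu_u(0, \tau_u). \]
If $m \geq 1$ the product is positive, so $\beta_w \leq \mu_w$. If $m = 0$ we only need $\mu_w \geq 0$, which is clear from \eqref{eqn_count}.
\end{proof}

\begin{proposition}\label{prop_ALT_higher}
Let $(K, \rhobar)$ be allowable, with $\rhobar$ automorphic. Then every potentially automorphic lift $\rho$ of $\rhobar$, of any weight, is automorphic.
\end{proposition}
\begin{proof}
By Propositions \ref{prop_product} and \ref{prop_patching}(2), it suffices to show that for each $v | p$ the component $c$ containing $\rho|_{G_{K_v}}$ is realizable over $K$. Let $\lambda_v$ be its weight and choose $\tau_v$ with $\langle \tau_v, c \rangle \neq 0$. Choose automorphic lifts $\rho_1, \dots, \rho_m$ realizing the components that contribute to $\beta_v(\lambda_v, \tau_v)$.

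Finitely many irreducible, regular, totally odd compatible systems of rank 2 become automorphic simultaneously over a totally real Galois extension, which can be taken linearly disjoint from any given finite extension \cite[Theorem 5.4.1]{BLGGT14}. Apply this to $\rho, \rho_1, \dots, \rho_m$, and let $L$ be the fixed field of a decomposition group at $v$. That group is solvable, so all these representations are automorphic over $L$. Moreover $L$ has a place $w$ with $L_w = K_v$.

The components at $w$ that are realizable over $L$ thus include $c$ and all those contributing to $\beta_v$. But $\beta_w = \mu_w = \mu_v = \beta_v$ by Proposition \ref{prop_product}. So $c$ already contributes to $\beta_v$.
\end{proof}

\section{A trace formula}\label{sec_trace}

\subsection{The family and its traces}\label{subsec_family}

In this section we fix the following data:
\begin{itemize}
\item a totally real field $F$ of even degree, regarded as a subfield of $\R$, and a finite totally real Galois extension $F'/F$;
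\item an odd prime $r$, and a place $\fq \nmid 2r$ of $F$ that splits completely in $F'$, such that $q_\fq$ is a square and $q_\fq \equiv -1 \bmod r$.
\end{itemize}
Call a representation of $\bG_\fq$ \emph{good} if, up to a quadratic twist, its inertial type is $\chi \oplus \chi^{-1}$ with $\chi$ of order $r$. Frobenius interchanges the two characters. The corresponding Galois representation is therefore irreducible modulo every prime not dividing $r q_\fq$.

For $n \geq 0$, let $\cC_n$ be the set of potentially automorphic representations $\pi$ of $\GL_2(\A_F)$ with trivial central character such that:
\begin{itemize}
\item $\pi$ has weight $n$ at the given embedding $F \subset \R$ and weight 0 at the others;
\item $\pi_\fq$ is good;
\item $\pi$ is automorphic over $F'$, and is \emph{not} automorphic over $F$.
\end{itemize}
This set is stable under $\Aut(\bbC/F)$ and under quadratic twists. By the last paragraph of \S\ref{subsec_automorphy}, the Galois representations of its members stay irreducible over every finite extension. In particular, the group of quadratic characters acts freely on $\cC_n$.

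Let $S$ be the set of places of $F$ above a finite set of primes. We require this set of primes to contain the divisors of $30\, r\, q_\fq \operatorname{disc}(F')$, and to be so large that the ring of $S$-integers is principal.

\begin{lemma}\label{lem_residual}
Let $\pi \in \cC_n$, let $p$ be a prime not below $S$, and let $\rhobar$ be the reduction of $r_\iota(\pi)$ for some $\iota : \Qbar_p \cong \bbC$. Then $(K, \rhobar|_{G_K})$ is allowable for every field $F \subset K \subset F'$, and $\rhobar$ is not automorphic.
\end{lemma}
\begin{proof}
We have $[F'(\zeta_p) : F'] = p - 1$. The places above $\fq$ split in the quadratic subextension $F'(\sqrt{\pm p})$, because $q_\fq$ is a square. So $\rhobar$ is irreducible over that subextension, and hence over $F'(\zeta_p)$. The last assertion follows from Proposition \ref{prop_ALT_higher}.
\end{proof}

We count the members of $\cC_n$ up to twist, and accordingly use test measures that come from $\SL_2$. Let $U_v^+$ and $I_v^+$ be the intersections of $U_v$ and $I_v$ with the image of $\SL_2(F_v)$, an open normal subgroup of $\bG_v$. Let $e_v$ and $i_v$ be their Haar probability measures. For $m \geq 1$, let $u_{v,m}$ be the restriction to $I_v^+ \diag(\varpi_v^{2m}, 1) I_v^+$ of the Haar measure giving $I_v^+$ volume one.

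A generic irreducible representation of $\bG_v$ with $I_v^+$-fixed vectors is a quadratic twist of the Steinberg representation or of an unramified one. Write $\alpha, \beta$ for the Frobenius eigenvalues of the latter, so that $\alpha\beta = q_v$. The traces are as follows.
\begin{equation}\label{eqn_table}
\begin{array}{l|ccc}
 & e_v & i_v & u_{v,m} \\ \hline
\text{twist of unramified} & 1 & 2 & \alpha^{2m} + \beta^{2m} \\
\text{twist of Steinberg} & 0 & 1 & 1
\end{array}
\end{equation}

Let $\cH_v$ be the complex vector space spanned by the locally constant measures on $U_v^+$ and, if $v \notin S$, by the $u_{v,m}$. A \emph{test measure} is a product $f = \otimes_v f_v$ over the finite places, with $f_v \in \cH_v$ and with $f_v = e_v$ for almost all $v$. The number $\tr \pi(f) = \prod_v \tr \pi_v(f_v)$ depends only on the class $[\pi]$ of $\pi$ modulo quadratic twists. We define
\[ \Theta_n(f) = \sum_{[\pi],\ \pi \in \cC_n} \tr \pi(f). \]

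Let $\Sigma \supset S$ be a finite set outside which $f_v = e_v$, and let $N_\Sigma$ be the number of quadratic characters unramified outside $\Sigma$. Since the $S$-integers form a principal ring, each contributing class has exactly $N_\Sigma$ members that are unramified outside $\Sigma$. Hence
\begin{equation}\label{eqn_Sigma}
\Theta_n(f) = \frac{1}{N_\Sigma} \sum_{\substack{\pi \in \cC_n \\ \text{unramified outside } \Sigma}} \ \prod_{v \in \Sigma} \tr \pi_v(f_v).
\end{equation}
The base changes to $F'$ of the contributing $\pi$ have level bounded independently of $n$, and each arises from at most $[F' : F]$ representations $\pi$. So the sum has $O((n+1)^{[F':F]})$ non-zero terms.

For $g \in \PGL_2$ put $\bs(g) = (\tr g)^2/\det g$. Let $P_n \in \Z[X]$ be the monic polynomial of degree $n$ such that $\tr(g \mid V_n) = P_n(\bs(g))$. Here is the main result of this section.

\begin{theorem}\label{thm_trace}
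For each test measure $f$ there are unique complex numbers $D_s(f)$, indexed by $s \in F \cap [0,4]$ and almost all zero, such that
\[ \Theta_n(f) = \sum_s D_s(f) P_n(s) \qquad \text{for all } n \geq 0. \]
If $D_s(f) \neq 0$, then $s \in \bs(\supp f_v)$ for every $v \notin S$.
\end{theorem}

Uniqueness is clear, since the $P_n$ form a basis of the polynomial ring. For existence we may assume, by linearity, that each $f_v$ is either a $\Q$-valued measure on $U_v^+$ or one of the $u_{v,m}$. We fix such an $f$ for the rest of the section. Then $\Theta_n(f)$ is fixed by $\Aut(\bbC/F)$, so it lies in $F$.

\subsection{Interpolation in the weight}

\begin{proposition}\label{prop_measure}
Let $v \notin S$. There is a bounded measure $\mathbf{m}_v$ on $\supp f_v$, with values in a finite extension of $F_v$, such that
\[ \Theta_n(f) = \int P_n(\bs(g)) \, d\mathbf{m}_v(g) \qquad \text{for all } n \geq 0. \]
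\end{proposition}
\begin{proof}
Let $p$ be the residue characteristic of $v$. Choose $\iota : \Qbar_p \cong \bbC$ such that $\iota^{-1}|_F$ induces $v$, and suppress it from the notation. We regard $V_n$ as a representation of $\bG_v$ through the resulting embedding $F_v \to \Qbar_p$. For $\pi \in \cC_n$, the representation $r_\iota(\pi)$ has weight $n$ at this embedding and weight 0 at all the others. Use \eqref{eqn_Sigma}, with a set $\Sigma$ containing the places above $p$.

Only finitely many residual representations contribute as $n$ varies. Indeed, their restrictions to $G_{F'}$ all occur in weight 0 at one fixed level. Likewise only finitely many tuples $c^v = (c_u)_{u \in \Sigma - \{v\}}$ of components contribute. They have weight 0, and $c_\fq$ is of good type. We may therefore fix $\rhobar$ and $c^v$, arising from some contributing representation $\pi_0$, and treat the corresponding part $\Theta'_n$ of the sum in \eqref{eqn_Sigma}. We will express $\Theta'_n$ as a Lefschetz number.

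Let $K$ be the fixed field in $F'$ of the decomposition group of a place $w' | v$, and let $w$ be the place of $K$ below $w'$. Then $K_w = F_v$ and $F'/K$ is solvable. So every member of every $\cC_n$ is automorphic over $K$.

\begin{lemma}\label{lem_points}
Let $x$ be a lift of $\rhobar$ over $F$ that is unramified outside $\Sigma$ and lies on $c^v$. Then $x \cong r_\iota(\pi)$ for some $\pi \in \cC_n$ if and only if $x|_{G_{F_v}}$ lies on a component of the weight of $V_n$ that is realizable over $K$ at $w$.
\end{lemma}
\begin{proof}
We have just seen that the condition is necessary. Suppose that it holds. By solvable base change, $x|_{G_{F'}}$ lies on a component realizable over $F'$ at $w'$. Conjugating by $G_F$, we see that the same is true at every place above $v$. At all other places it has weight 0. So $x|_{G_{F'}}$ is automorphic, by Propositions \ref{prop_product} and \ref{prop_patching}(2). Finally $x$ is good at $\fq$, and it is not automorphic because $\rhobar$ is not (Lemma \ref{lem_residual}).
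\end{proof}

\emph{Construction of a complex.} Apply Proposition \ref{prop_patching}(3) over $K$, with $T$ the set of places above $\Sigma$. Write $R_\infty = R_v \ctimes A_0$, where $A_0$ is a power series ring over $\widehat{\otimes}_{u \in T - \{w\}} R_u$. Let $z$ be an $\cO$-point of $A_0$ lying over the point defined by $r_\iota(\pi_0)|_{G_K}$, and let $c(z)$ be the unique tuple of components through it. Choose $W^w$ to be a lattice in $V_{\lambda^w} \otimes \tau^w$, where $\lambda^w$ is the weight of $z$ and $m_0 = \langle \tau^w, c(z) \rangle > 0$.

The ring $A_0$ acts on $M_\infty$ through the reduced quotient $A$ defined by the tuples $c'$ of weight $\lambda^w$ with $\langle \tau^w, c' \rangle \neq 0$. The point $z$ is a regular point of $A[1/p]$. Choose $y_1, \dots, y_a \in \ker z$ such that $\varpi, y_1, \dots, y_a$ is a system of parameters of $A$. Let $m_1 \geq 1$ be the length at $z$ of the Artinian ring $A[1/p]/(y)$.

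Put $B = \widehat{\otimes}_{u \in \Sigma - \{v\}} R_u^{c_u}$. Take the presentation \eqref{eqn_presentation} of the deformation ring $R_\Sigma$ of $\rhobar$ \emph{over $F$}, with variables $X_1, \dots, X_h$ and relations $\phi_1, \dots, \phi_{h+d}$. Let $C$ be the Koszul complex of the sequence $(\phi_1, \dots, \phi_{h+d}, y_1, \dots, y_a)$ on the module
\[ M_\infty \ctimes_{\cO} B[[X_1, \dots, X_h]]. \]
This is a bounded complex of projective compact $\cO[[U_v]]$-modules. It has commuting actions of $\bG_v$ and of $\mathcal{R} = R_v \ctimes A \ctimes B[[X_1, \dots, X_h]]$.

Choose an open pro-$p$ subgroup $J \subset U_v$ under which $f_v$ is bi-invariant, and let $\Lambda = \cO[[J]]$. The complex $C \otimes_\Lambda \cO$ is the Koszul complex of a finitely generated $\mathcal{R}$-module, whose support lies over finitely many components $c_v$ of weight 0. Its homology is therefore supported on the spectra of the rings $R(c_v, c^v) \otimes_\cO A/(y)$. These are finite over $\cO$ by Theorem \ref{thm_lifts}(1). Hence $C \otimes_\Lambda \F$ has finite-dimensional homology. Passing to a minimal complex over the local ring $\Lambda$, we obtain a bounded complex $C'$ of \emph{finite} free $\Lambda$-modules and inverse homotopy equivalences $j_1 : C' \to C$ and $j_2 : C \to C'$.

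The function $x \mapsto \prod_{u \in \Sigma - \{v\}} \tr \pi_{x,u}(f_u)$ on the pure points of $B[1/p]$ is given by an element of $B[1/p]$. Indeed, by \S\ref{subsec_components} and \eqref{eqn_table}, each factor is either constant or the trace of a power of Frobenius on the Weil--Deligne representation (see \cite[\S 2]{Kis08} if $u | p$). Multiply this element by an element of $A[1/p]$ that is 1 at $z$ and 0 at the other points of $A[1/p]/(y)$. Call the product $b$. Let $\ell_n$ be the alternating sum of the traces of $b f_v$ on the cohomology of the complex $\Hom_J(C, V_n)$ of continuous homomorphisms.

\emph{The numbers $\ell_n$ are given by a measure.} The measure $f_v$ is a linear combination of double coset operators $[JgJ]$, with $JgJ = \bigsqcup_t g_t J$ contained in $\supp f_v$. After scaling $b$ to be integral, the operator $b[JgJ]$, transported to $\Hom_J(C', V_n)$, sends $\varphi$ to
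\[ \xi \longmapsto \sum_t g_t \, \varphi\big( j_2 ( g_t^{-1} b \, j_1(\xi) ) \big). \]
Let $(\xi_i)$ be a basis of one term of $C'$. Let $\omega_{t,i} \in \Lambda$ be the coefficient of $\xi_i$ in $j_2(g_t^{-1} b \, j_1(\xi_i))$. The trace on that term is $\sum_{t,i} \tr(g_t \omega_{t,i} \mid V_n)$. This is the integral of $\tr(\,\cdot \mid V_n)$ against $\sum_{t,i} g_t \omega_{t,i}$, which is a bounded measure on $JgJ$ independent of $n$.

\emph{We have $\ell_n = m_0 m_1 \Theta'_n$.} The cohomology of $\Hom_J(C, V_n)$ is dual to the Koszul homology of
\[ \big( M(\Ind_J^{U_v} V_n^\circ \otimes W^w) \ctimes B[[X_1, \dots, X_h]] \big)[1/p], \]
where $V_n^\circ \subset V_n$ is a lattice. This homology is supported at finitely many points $(x, z')$, with $x$ a point of $R_\Sigma$ lying on $c^v$. By the choice of $b$, only points with $z' = z$ contribute to $\ell_n$. By Propositions \ref{prop_patching}(1) and \ref{prop_product} and Lemma \ref{lem_points}, the $x$ that occur with $z$ are exactly the $r_\iota(\pi)$ for which $\pi$ is counted in $\Theta'_n$ and $\pi_v^J \neq 0$.

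Fix such an $x = r_\iota(\pi)$, and let $c_v$ be its component at $v$. As $x$ is pure, the local ring of $(R_v^{c_v} \ctimes A \ctimes B[[X_1, \dots, X_h]])[1/p]$ at $(x, z)$ is regular, of dimension $h + d + a$, and the module above is free over it.

The tangent space of $R(c_v, c^v)[1/p]$ at $x$ consists of de Rham classes. By purity it lies in $H^1_f(F, \ad^0 x)$, which injects into $H^1_f(F', \ad^0 x)$. This last group vanishes, as it does for every Hilbert modular form of regular weight without complex multiplication \cite[Theorem B]{NT23}. So the quotient of our regular local ring by the $h + d + a$ elements $(\phi, y)$ has length $m_1$, and these elements form a regular sequence. The Koszul homology at $(x, z)$ is therefore concentrated in degree 0. It has a Hecke-stable filtration with $m_1$ graded pieces, each isomorphic to the fibre of the module at $(x, z)$.

The dual of that fibre is $\Pi^J$, where
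\[ \Pi = \varinjlim_{J'} \Hom_{J'}(M_\infty/\mathfrak{p} M_\infty, V_n) \]
and $\mathfrak{p} \subset R_\infty$ is the prime of the point $(x|_{G_{F_v}}, z)$. This is a smooth representation of $\bG_v$. Proposition \ref{prop_patching}(1), applied to all $\tau_w$, shows that $\Pi \cong \pi_v^{\oplus m_0}$ as representations of $U_v$. It remains to check that $\tr \Pi(f_v) = m_0 \tr \pi_v(f_v)$.

This is clear if $f_v$ is supported on $U_v^+$. Let $f_v = u_{v,m}$. If $\pi_v$ has no $I_v^+$-fixed vector, both sides vanish. Otherwise we twist $\pi_v$ and $\Pi$ by the same quadratic character so that $\pi_v$ is Steinberg or unramified. In the first case $\Pi^{U_v} = 0$, so every constituent of $\Pi$ with Iwahori-fixed vectors is an unramified quadratic twist of the Steinberg representation, and \eqref{eqn_table} applies. In the second case, Proposition \ref{prop_patching}(3) shows that the $m_0$ spherical constituents of $\Pi$ are isomorphic to $\pi_v$. They account for all $2m_0$ dimensions of $\Pi^{I_v}$, so again the traces agree.

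Summing over $x$ gives $\ell_n = m_0 m_1 \Theta'_n$. Since $m_0 m_1$ does not depend on $n$, the proposition follows.
\end{proof}

\subsection{Rationality}

\begin{proof}[Proof of Theorem \ref{thm_trace}]
Let $\Phi : F[X] \to F$ be the linear form with $\Phi(P_n) = \Theta_n(f)$. Consider the Hankel determinants
\[ \delta_n = \det \big( \Phi(X^{i+j}) \big)_{0 \leq i, j < n}. \]
We first show that $\delta_n = 0$ for large $n$.

The number $\tr \pi_v(f_v)$ is bounded as $\pi_v$ runs over the irreducible tempered representations, and all $\Aut(\bbC)$-conjugates of members of $\cC_n$ are tempered. So every archimedean absolute value of $\Theta_n(f)$ is $O((n+1)^{[F':F]})$.

There is also an integer $N \geq 1$ such that $N^{n+1} \Theta_n(f)$ is integral for all $n$. Indeed, the trace of a measure on $U_v^+$ is a fixed rational combination of character values of a finite group. For the eigenvalues in \eqref{eqn_table}, the numbers $q_v^n \alpha$ and $q_v^n \beta$ are algebraic integers: they are units away from the residue characteristic of $v$, and at that prime we use weak admissibility and the fact that the Hodge--Tate weights are at least $-n$.

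Now $X^n$ is a combination of $P_0, \dots, P_n$ with non-negative integer coefficients whose sum is at most $4^n$. It follows that $N^{n^2} \delta_n$ is an integer of $F$ whose norm has absolute value at most $C_0^{n^2}$, for some constant $C_0$.

Let $v \nmid N$ be a place outside $S$ with $f_v = e_v$. By Proposition \ref{prop_measure}, there is a constant $C_v$ such that $|\Phi(P)|_v \leq C_v \sup_{\cO_v} |P|_v$ for all polynomials $P$. Writing $i = a q_v + a'$ with $0 \leq a' < q_v$, put $Q_i = (X^{q_v} - X)^a X^{a'}$. This polynomial is monic of degree $i$, so $\delta_n = \det(\Phi(Q_i Q_j))$. Its values on $\cO_v$ are divisible by $\varpi_v^a$. Therefore
\[ \operatorname{ord}_v(\delta_n) \geq 2 \sum_{i < n} \lfloor i/q_v \rfloor - O_v(n) = n^2/q_v - O_v(n). \]
The series $\sum_v (\log q_v)/q_v$ diverges, so we can choose finitely many such places for which the sum exceeds $\log C_0$. Comparing with the bound on the norm, we get $\delta_n = 0$ for all large $n$.

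By Kronecker's criterion, $\Phi$ vanishes on a non-zero ideal of $F[X]$. Let $Q$ be the monic generator of the largest such ideal. Take any $v \notin S$, and push $\mathbf{m}_v$ forward to a measure $\mathbf{m}'_v$ on the compact set $Z_v = \bs(\supp f_v) \subset F_v$. Polynomials are dense in the continuous functions on $Z_v$, so $Q \, \mathbf{m}'_v = 0$. Thus $\mathbf{m}'_v$ is a finite combination of point masses. By the minimality of $Q$, the points with non-zero mass are exactly its roots, and these roots are simple.

So $Q$ splits into distinct linear factors over $F_v$, with roots in $Z_v$, for every $v \notin S$. By the Chebotarev density theorem it splits over $F$. We obtain $\Phi(P) = \sum_s D_s(f) P(s)$, summed over the roots of $Q$.

Finally, write $s = t + 2 + t^{-1}$. If $s \notin [0,4]$, then $t$ is real, we may take $|t| > 1$, and $P_n(s) = (t^{n+1} - t^{-n})/(t - 1)$. Distinct $s$ give distinct $t$. As $\Theta_n(f)$ grows polynomially, no such $s$ occurs.
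\end{proof}

\section{Modularity of compatible systems}\label{sec_descent}

We keep the notation of \S\ref{sec_trace}. Our aim is to show that $\cC_0$ has no member that is Steinberg above 2, and then to deduce a descent theorem.

\subsection{Orbital integrals modulo 2}

For $s \in F$ with $0 < s < 4$, let $E_s = F(\sqrt{s - 4})$, a quadratic extension of $F$. For $v \notin S$ we need two more elements of $\cH_v$. The first is
\[ t_v = u_{v,1} + (2q_v + 2) e_v - i_v. \]
By \eqref{eqn_table}, its trace is $(\alpha + \beta)^2$ on twists of unramified representations, and zero on all other generic representations. The second is the uniform probability measure $\nu_v$ on the set of elements of $U_v$ with non-trivial unipotent reduction. Let $U_v(1)$ be the kernel of reduction. The trace of $\nu_v$ on $\pi_v$ is the trace of a unipotent element on $\pi_v^{U_v(1)}$, so it is an algebraic integer.

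\begin{lemma}\label{lem_orbital}
Let $0 < s < 4$ and $v \notin S$. Fix the factors $f^v$ of a test measure away from $v$, and put $D(f_v) = D_s(f_v \otimes f^v)$.
\begin{enumerate}
\item Let $\varphi$ be a locally constant function on $U_v^+$. If $D(e_v) = 0$ then $D(\varphi e_v) = 0$. If $\varphi$ takes the constant value $a$ on $\bs^{-1}(s) \cap U_v^+$, then $D(\varphi e_v) = a D(e_v)$.
\item If $v$ is inert in $E_s$, then $D(t_v) \in 2 \Z_{(2)} D(e_v)$.
\item If $v$ is ramified in $E_s$, then $D(e_v)$ and $D(t_v)$ lie in $2 \Z_{(2)} D(\nu_v)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\Omega \subset \bG_v$ be the union of the conjugates of $U_v^+$. A locally constant measure with compact support in $\Omega$ is a finite sum of conjugates of measures on $U_v^+$. By the uniqueness in Theorem \ref{thm_trace}, $D(f_v)$ is linear in $f_v$ and depends only on its traces. So $D$ extends from $U_v^+$ to a conjugation-invariant distribution on $\Omega$. By the same theorem, this distribution is supported on $\bs^{-1}(s)$.

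Since $s \neq 0, 4$, the set $\bs^{-1}(s)$ is a single closed conjugacy class. If it does not meet $U_v^+$, the distribution is zero. Otherwise the distribution is a multiple of the orbital integral $O_\gamma$ of an element $\gamma \in \SL_2(\cO_v)$ with $(\tr \gamma)^2 = s$. As $O_\gamma(e_v) > 0$, part (1) follows.

Now suppose that $v$ does not split in $E_s$. On the support of $u_{v,1}$, the function $\bs$ takes values that are squares of negative valuation, so $\bs - 4$ is a square there. Hence $D(u_{v,1}) = 0$, and we may assume that $\gamma$ exists. It is elliptic. Its fixed points in the tree of $\bG_v$ form a finite ball, say with $n_0$ vertices, of which $n_1$ have exactly one fixed neighbour. These $n_1$ vertices are the ones at which $\gamma$ has non-trivial unipotent reduction.

Give $U_v$ volume one. Then $e_v$, $i_v$ and $\nu_v$ have densities $2$, $2(q_v + 1)$ and $q_v$ on their supports. There are $2(n_0 - 1)$ fixed oriented edges. Integrating over all of $\bG_v$, we find
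\[ O_\gamma(e_v) = 2 n_0, \qquad O_\gamma(i_v) = 4(n_0 - 1), \qquad O_\gamma(\nu_v) = q_v n_1. \]
If $v$ is inert, the ball is centred at a vertex. Then $n_0$ is odd, because $q_v + 1$ is even, and (2) follows. If $v$ is ramified, the ball is centred at the midpoint of an edge. Then $n_0 = 2(1 + q_v + \dots + q_v^a)$ and $n_1 = 2 q_v^a$ for some $a \geq 0$, and (3) follows.
\end{proof}

\subsection{The parity argument}

\begin{proposition}\label{prop_empty}
There is no $\pi \in \cC_0$ such that $\pi_v$ is the Steinberg representation for all $v | 2$.
\end{proposition}
\begin{proof}
Suppose that $\pi_1$ is such a representation. For $v | 2$ put $f_v = i_v - 2e_v$. Its trace is 1 on quadratic twists of the Steinberg representation and 0 on the other generic representations. For the remaining $v \in S$, let $f_v$ be the Haar probability measure of an open subgroup of $U_v^+$ that fixes a non-zero vector of $\pi_{1,v}$. We may assume that $S$ was chosen to contain the ramified places of $\pi_1$.

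Choose a place $w_0 \notin S$ with $q_{w_0} \equiv 3 \bmod 4$. Take $u_{w_0, m}$ at $w_0$ and $e_v$ at all other places outside $S$. By \eqref{eqn_table}, the resulting value of $\Theta_0$ is a non-empty sum of $m$th powers of non-zero numbers, with positive coefficients. So it is non-zero for some $m \geq 1$. We fix this $m$ and put $f_{w_0} = u_{w_0, m}$.

Fix $\iota : \Qbar_2 \cong \bbC$, use it to identify the two fields, and normalize the valuation by $\val(2) = 1$. Let $\cL$ be the set of test measures $f$ that have the factors just chosen at $S \cup \{w_0\}$, and that satisfy $\tr \pi_v(f_v) \in \Zbar_2$ for all $v$ and all $\pi \in \cC_0$. The measures $e_v$, $t_v$ and $\nu_v$ have this integrality property. Put
\[ j = \inf_{f \in \cL} \val \Theta_0(f), \]
so that $0 \leq j < \infty$.

Suppose that $f \in \cL$ and $D_s(f) \neq 0$. By Theorem \ref{thm_trace}, $s$ is a square of negative valuation in $F_{w_0}$. Hence $0 < s < 4$ and $w_0$ splits in $E_s$. In particular $E_s \neq F(\sqrt{-1})$.

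\begin{lemma}\label{lem_isolate}
Let $f \in \cL$ and suppose that $D_s(f) \neq 0$. Then there is an $f' \in \cL$ with $D_s(f') = D_s(f)$ and $D_{s'}(f') = 0$ for all $s' \neq s$. In particular $\val D_s(f) \geq j$.
\end{lemma}
\begin{proof}
Since $E_s \neq F(\sqrt{-1})$, infinitely many places $w$ split in $E_s$ and have $q_w \equiv 3 \bmod 4$. Choose one outside $S$, with $f_w = e_w$, at which $0$, $4$ and the finitely many $s'$ with $D_{s'}(f) \neq 0$ are integral and pairwise incongruent. Replace $e_w$ by $\varphi e_w$, where $\varphi$ is the characteristic function of the set of $g \in U_w^+$ with $\bs(g) \equiv s \bmod w$.

This set is the preimage of a conjugacy class in $\PGL_2(k(w))$ whose centralizer has order $q_w - 1$. So every trace of $\varphi e_w$ is an algebraic integer multiplied by the 2-adic unit $2/(q_w - 1)$. The new test measure $f'$ therefore lies in $\cL$. Lemma \ref{lem_orbital}(1) gives the stated values of $D_{s'}(f')$. Finally $\Theta_0(f') = D_s(f)$, because $P_0 = 1$.
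\end{proof}

\begin{lemma}\label{lem_nonsolvable}
There is an $f \in \cL$ with $\val \Theta_0(f) < j + 1$ such that, for every $\pi \in \cC_0$ with $\tr \pi(f) \neq 0$, the reduction of $r_\iota(\pi)$ has non-solvable image.
\end{lemma}
\begin{proof}
By Lemma \ref{lem_isolate}, there is an $f' \in \cL$ with $\val \Theta_0(f') < j + 1$ and with $D_s(f') \neq 0$ for just one $s$. Write $s = t + 2 + t^{-1}$ with $t \in E_s$. The element $t$ is not a unit above $w_0$. Let $\Sigma \supset S$ be a finite set outside which $f'_v = e_v$. We will modify $f'$ at one further place, so as to exclude the dihedral representations that are not covered by Theorem \ref{thm_ALT2}(1).

Let $\mathcal{E}$ be the finite set of quadratic extensions $L/F$ that are unramified outside $\Sigma$ and split at all places above 2. For $v \in \Sigma$, the representations on which $f'_v$ has non-zero trace have finitely many inertial types. Choose an odd ideal $\mathfrak{n}$ which bounds, at the odd places of $\Sigma$, the conductor of any character of any $L \in \mathcal{E}$ whose restriction to inertia occurs in the reduction of one of these types. For each $L \in \mathcal{E}$ choose $\alpha_L \equiv 1 \bmod \mathfrak{n}$ generating a positive power of a prime of $L$ above 2. Let $t_L$ be the quotient of $\alpha_L$ by its conjugate over $F$.

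Let $L_0$ be the compositum of $E_s$ and the fields in $\mathcal{E}$. Each of $t$ and the $t_L$ has non-zero valuation somewhere. So for a large prime $\ell$, none of them is an $\ell$th power in $L_0$, and hence none is an $\ell$th power in $L_0(\zeta_\ell)$. If also $\ell > |\mathcal{E}| + 1$, some linear form on the $\F_\ell$-vector space that they span modulo $\ell$th powers is non-zero on all of them. By Kummer theory and the Chebotarev density theorem, we can then find a place $w \notin \Sigma$ that splits completely in $L_0(\zeta_\ell)$, and a character $\theta$ of $k(w)^\times$ of order $\ell$, such that
\[ \theta(t) \neq 1, \qquad \theta(t_L) \neq 1 \quad (L \in \mathcal{E}). \]
Here we reduce modulo a fixed place above $w$.

Let $\varphi$ be the character of the principal series representation of $\PGL_2(k(w))$ induced from $\diag(a, a') \mapsto \theta(a/a')$. Obtain $f$ from $f'$ by replacing $e_w$ by $\varphi e_w$. The traces of $\varphi e_w$ are multiplicities, so $f \in \cL$. They vanish unless the inertial type at $w$ is a quadratic twist of $\theta \oplus \theta^{-1}$. By Lemma \ref{lem_orbital}(1),
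\[ \Theta_0(f) = \big( \theta(t) + \theta(t)^{-1} \big) \Theta_0(f'). \]
The first factor is a 2-adic unit, so $\val \Theta_0(f) < j + 1$.

Let $\pi \in \cC_0$ have $\tr \pi(f) \neq 0$, and let $\rhobar$ be the reduction of $r_\iota(\pi)$. It is irreducible, because $\pi_\fq$ is good. It has trivial determinant and is unramified outside $\Sigma \cup \{w\}$, since quadratic characters are trivial modulo 2. At each $v | 2$, the representation $\pi_v$ is a quadratic twist of the Steinberg representation. So $r_\iota(\pi)$ is ordinary at $v$ and $\rhobar|_{G_{F_v}}$ is unipotent.

Suppose that $\rhobar$ has solvable image. Then $\rhobar = \Ind_{G_L}^{G_F} \chi$ for a quadratic extension $L/F$ and a character $\chi$ of odd order whose conjugate is $\chi^{-1}$. Inertia at $w$ has image of odd order, so $L$ is unramified outside $\Sigma$. As $\pi$ is not automorphic, Theorem \ref{thm_ALT2}(1) shows that $L \in \mathcal{E}$.

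View $\chi$ as an idele class character and evaluate it at $\alpha_L$. Its local components above 2 and at infinity are trivial. At the other places not above $w$, the local component is trivial on $\alpha_L$ by the choice of $\mathfrak{n}$. The two places above $w$ together contribute $\theta(t_L)^{\pm 1}$, which is not 1 in $\overline{\F}_2$. This contradicts the triviality of $\chi$ on $L^\times$.
\end{proof}

We can now finish the proof. Take $f$ as in Lemma \ref{lem_nonsolvable}, and let $\Sigma \supset S$ now be a finite set outside which $f_v = e_v$. Let $\mathcal{X}$ be the finite set of classes $[\pi]$ in $\cC_0$ with $\tr \pi(f) \neq 0$, each represented by a member unramified outside $\Sigma$. Let $L_1, \dots, L_h$ be all the quadratic extensions of $F$ unramified outside $\Sigma$.

For $[\pi] \in \mathcal{X}$ and $1 \leq i \leq h$, there are infinitely many places $v$ inert in $L_i$ at which $\tr \pi_v(t_v) = (\tr r_\iota(\pi)(\Frob_v))^2$ is a 2-adic unit. Otherwise the reduction $\rhobar$ of $r_\iota(\pi)$ would have trace zero on $G_F - G_{L_i}$. Then $\rhobar(g)^2 = 1$ for all $g$ in this coset, which would make $\rhobar(G_{L_i})$ abelian. Choose such places $v(\pi, i) \notin \Sigma$, all distinct.

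Introduce a variable $Y_v$ for each of these places, and consider the polynomial
\[ 1 - \prod_{[\pi] \in \mathcal{X}} \Big( 1 - \prod_{i=1}^h \frac{Y_{v(\pi,i)}}{\tr \pi_{v(\pi,i)}(t_{v(\pi,i)})} \Big) = \sum_Q a_Q \prod_{v \in Q} Y_v. \]
Its coefficients $a_Q$ lie in $\Zbar_2$. Every set $Q$ that occurs contains, for each $i$, a place inert in $L_i$. For each $[\pi] \in \mathcal{X}$, the polynomial takes the value 1 at $Y_v = \tr \pi_v(t_v)$.

Let $f_Q \in \cL$ be obtained from $f$ by replacing $e_v$ by $t_v$ for $v \in Q$. The trace of $t_v$ vanishes whenever that of $e_v$ does, so only classes in $\mathcal{X}$ contribute to $\Theta_0(f_Q)$. Therefore
\begin{equation}\label{eqn_final}
\Theta_0(f) = \sum_Q a_Q \Theta_0(f_Q) = \sum_Q \sum_s a_Q D_s(f_Q).
\end{equation}
Consider a non-zero term $D_s(f_Q)$. If $E_s$ is one of the $L_i$, then it is inert at a place where the factor of $f_Q$ is $t_v$. If not, then it is ramified at a place $v \notin \Sigma$, where the factor is $e_v$ or $t_v$. In both cases Lemma \ref{lem_orbital} gives $D_s(f_Q) \in 2 \Z_{(2)} D_s(f'')$ for some $f'' \in \cL$. By Lemma \ref{lem_isolate}, $\val D_s(f_Q) \geq j + 1$. Then \eqref{eqn_final} gives $\val \Theta_0(f) \geq j + 1$, contrary to the choice of $f$.
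\end{proof}

\subsection{Descent}

\begin{theorem}\label{thm_descent}
Let $F$ be a totally real field, let $p$ be any prime, and let $\rho : G_F \to \GL_2(\Qbar_p)$ be potentially automorphic of weight 0. Then $\rho$ is automorphic.
\end{theorem}
\begin{proof}
Write $\rho = r_\iota(\pi)$, with $\pi$ automorphic over a totally real Galois extension $F'/F$. Suppose that $\pi$ is not automorphic. These assumptions persist if we replace $F$ by a solvable totally real extension and $F'$ by the compositum. The character $\epsilon \det \rho$ is totally even and of finite order. So we may assume that it is trivial and that $[F : \Q]$ is even.

By \S\ref{subsec_automorphy}, the base change of $\pi$ to $F'$ does not have complex multiplication. Its residual images therefore contain $\SL_2(\F_r)$ for almost all primes $r$ \cite[Proposition 3.8]{Dim05}. Choose a large prime $r \equiv 1 \bmod 4$ that splits completely in the Hecke field of this base change and is unramified in $F'$. Let $\varrho$ be an $r$-adic representation attached to $\pi$. Then $\overline{\varrho}(G_{F'}) = \GL_2(\F_r)$ in a suitable basis.

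Choose a place $\fq_0 \nmid 2r$ of $F$ that splits completely in $F'$, at which $\overline{\varrho}$ is unramified with Frobenius $\diag(1, \sqrt{-1})$. Make one more solvable base change, whose completions above $\fq_0$ are unramified quadratic and over which $\overline{\varrho}$ is trivial at every place above 2. The image of $G_{F'}$ still contains the perfect group $\SL_2(\F_r)$. Let $\fq$ be a place above $\fq_0$. Then $F$, $F'$, $r$ and $\fq$ are as in \S\ref{subsec_family}, and $\overline{\varrho}(\Frob_\fq)$ has eigenvalues $1$ and $-1$.

At $\fq$ there is a lift of good type. In a suitable basis it sends a generator of tame inertia to $\diag(\zeta_r, \zeta_r^{-1})$, and $\Frob_\fq$ to $\left(\begin{smallmatrix} 0 & -q_\fq \\ 1 & 0 \end{smallmatrix}\right)$. At each $v | 2$ we have $q_v \equiv 1 \bmod r$, and there is a Steinberg lift. Theorem \ref{thm_lifts}(1) gives a lift $\varrho'$ of $\overline{\varrho}$ of weight 0 that lies on the corresponding components.

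By Theorem \ref{thm_ALT}, $\varrho'$ is automorphic over $F'$. It is therefore pure, and so it is Steinberg at each $v | 2$. It is not automorphic over $F$, since otherwise Theorem \ref{thm_ALT} would make $\varrho$ automorphic. Thus $\varrho'$ defines a member of $\cC_0$, contradicting Proposition \ref{prop_empty}.
\end{proof}

\section{Modularity in odd characteristic}\label{sec_odd}

By a theorem of Tate, a projective representation of $S$-type lifts to a linear one over a larger finite field, and the lift is again of $S$-type (see \cite[\S 2.3]{AKT21}). So it suffices to prove Theorem \ref{introthm_main} for linear representations $\rhobar$.

If $\rhobar$ has solvable image, then it is automorphic by automorphic induction and the Langlands--Tunnell theorem \cite{Lan80, Tun81}. See \cite[\S 2.2]{AKT21}, and also \cite[\S 5]{All14} when $p = 2$. From now on we assume that the image is not solvable.

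\begin{theorem}\label{thm_odd}
Let $K$ be totally real and let $p$ be odd. Then every representation $\rhobar : G_K \to \GL_2(\overline{\F}_p)$ of $S$-type is automorphic.
\end{theorem}
\begin{proof}
By \cite[Theorem 5.1.1]{Sno09}, $\rhobar$ becomes automorphic over a totally real Galois extension that is linearly disjoint from its splitting field. So every finitely ramified lift of weight 0 is potentially automorphic by Theorem \ref{thm_ALT}, and automorphic by Theorem \ref{thm_descent}. It remains to find one such lift.

A lift is provided by \cite[Theorem 2.2]{AKT21} unless $\rhobar$ is \emph{exceptional}. This means that $p = 5$ and that the projective representation cuts out a $\PGL_2(\F_5)$-extension $K_0/K$ containing $\zeta_5$. In that case we use the auxiliary places of Khare and Thorne \cite{KT17}. Note that $K_0$ is linearly disjoint from every totally real extension of $K$ \cite[Lemma 3.1]{KT17}.

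Fix a determinant $\psi$, a set $T$, and a tuple $c$ of weight 0 that is potentially crystalline above 5. Local lifts of this kind exist, as in the proof of \cite[Theorem 2.2]{AKT21}. In Snowden's theorem we may prescribe the determinant of the automorphic lift, and the places above 5 at which it is ordinary. Combine it with the level lowering of \cite{SW01}, in the form given in \cite[\S 3.5]{Kis09a}. We obtain a finite totally real extension $L/K$ and an automorphic lift $\rho_0$ of $\rhobar|_{G_L}$ with the following properties:
\begin{itemize}
\item at the places above $T$, both $\rhobar$ and the inertial types of $c$ are trivial;
\item $\rho_0$ is unramified away from 5, and above 5 it lies on the components into which $c$ restricts.
\end{itemize}

Choose a place $u \notin T$ that splits completely in $L$ and whose Frobenius has order 5 in $\Gal(K_0/K)$. Then $q_u \equiv 1 \bmod 5$, and $\rhobar(\Frob_u)$ is a scalar multiple of a non-trivial unipotent matrix. Add $u$ to $T$, and let $c_u$ be the component of unramified twists of Steinberg type. Now raise the level of $\rho_0$ as in \cite[Lemma 3.5.3]{Kis09a}, so that $\rho_0$ lies on the tuple $c'$ into which $c$ restricts. This replaces $L$ by a tower of quadratic extensions, so the Frobenius elements above $u$ still have projective order 5.

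We claim that $R(c')$ is finite over $\cO$. As in Proposition \ref{prop_patching}(2), this follows by patching, once we know that Taylor--Wiles places can kill the dual Selmer group. The variant needed here is the one in \cite[\S\S 6--7]{KT17}, and we recall why it works.

At a place $u' | u$ of $L$ the Steinberg lifting ring is formally smooth. Its three coordinates are the invariant line and the upper right entries of Frobenius and of a generator of tame inertia. We may therefore impose this condition without a framing at $u'$. Its tangent space is a ramified line $\mathcal{N}$ in the two-dimensional space $H^1(L_{u'}, \ad^0 \rhobar)$. Consequently $\mathcal{N}^\perp$ contains no non-zero unramified class.

Taylor--Wiles places detect every class in $H^1(L, \ad^0 \rhobar(1))$ that is not inflated from $\Gal(K_0 L/L)$. A non-zero inflated class is unramified at $u'$. It is also non-zero there, because $\Frob_{u'}$ generates a Sylow 5-subgroup of $\Gal(K_0 L/L)$. So it does not lie in the dual Selmer group, and the claim follows.

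As in the proof of Lemma \ref{lem_base_change}, $R(c)$ is now finite over $\cO$ and of dimension at least one. It has a $\Qbar_5$-point, which is the required lift.
\end{proof}

\section{Modularity in characteristic 2}\label{sec_two}

The following theorem completes the proof of Theorem \ref{introthm_main}.

\begin{theorem}
Let $K$ be totally real. Then every representation $\rhobar : G_K \to \GL_2(\overline{\F}_2)$ with non-solvable image is automorphic.
\end{theorem}
\begin{proof}
After twisting, we may assume that $\rhobar$ takes values in $\SL_2(k)$ for a finite field $k$. All lifts will have determinant $\epsilon^{-1}$. We begin with Taylor's potential modularity argument \cite{Tay02}.

\begin{lemma}\label{lem_potential}
There is a totally real Galois extension $L/K$, linearly disjoint from the splitting field of $\rhobar$, such that $\rhobar|_{G_L}$ has an automorphic lift of weight 0 that is ordinary at all places above 2.
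\end{lemma}
\begin{proof}
Choose a totally real field $M$ in which 2 is inert with residue field $k$. Choose a prime $\mathfrak{l}$ of $M$ above a completely split prime $\ell \geq 7$, and an elliptic curve $E/K$ whose mod $\ell$ image contains $\SL_2(\F_\ell)$. Let $X/K$ be the moduli space of polarized abelian varieties $A$ with real multiplication by $\cO_M$, together with symplectic isomorphisms $A[2] \cong \rhobar$ and $A[\mathfrak{l}] \cong E[\ell]$. We take the polarization module to be that of $E \otimes \cO_M$. Then $X$ is smooth and geometrically connected.

At each real place $X$ has a point with $A = E_0 \otimes \cO_M$, where $E_0$ is a real elliptic curve. We choose the sign of its discriminant according to whether $\rhobar$ is trivial on complex conjugation. The level structures can be made symplectic, because in both characteristics the determinant is surjective on the centralizer of complex conjugation. Over a finite extension of $K_v$, for $v | 2$, a Tate curve gives in the same way a point with totally multiplicative reduction. This is an open condition.

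By the theorem of Moret-Bailly \cite[Proposition 3.1.1]{BLGGT14}, $X$ has a point $A$ with totally multiplicative reduction above 2, defined over a totally real Galois extension $L$ that is linearly disjoint from the splitting field of $\rhobar \times E[\ell]$. By Theorems \ref{thm_odd} and \ref{thm_ALT}, the $\mathfrak{l}$-adic cohomology $H^1$ of $A$ is automorphic. So is its 2-adic cohomology, which is the required lift.
\end{proof}

Suppose first that $\rhobar|_{G_{K_v}}$ is reducible over $\overline{\F}_2$ for every $v | 2$. It is then an extension of $\overline{\chi}^{-1}$ by $\overline{\chi}$ for some character $\overline{\chi}$, with Teichm\"uller lift $\chi$. By local duality, $H^2(K_v, \cO(\chi^2 \epsilon))$ is zero if $\chi \neq 1$ and is free of rank one if $\chi = 1$. In both cases the extension class lifts to $H^1(K_v, \cO(\chi^2 \epsilon))$. This gives an ordinary local lift of weight 0.

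By Theorem \ref{thm_lifts}(2), $\rhobar$ has a lift of weight 0 that is ordinary at all places above 2. This lift is potentially automorphic by Lemma \ref{lem_potential} and Theorem \ref{thm_ALT2}(2). It is automorphic by Theorem \ref{thm_descent}.

In general, we claim that $\rhobar|_{G_{K_v}}$ has a non-ordinary lift of weight 0 for every $v | 2$. If it is irreducible, then it is induced from a character of the unramified quadratic extension. Lift this to a de Rham character with Hodge--Tate weights 0 and 1 at the two extensions of each embedding of $K_v$, and induce. The determinant can be corrected by changing the character, since the group of principal units of $\Zbar_2$ is divisible. The resulting lift is irreducible, hence non-ordinary.

For the other places, let $K_1/K$ be a totally real quadratic extension in which a place $v | 2$ splits if $\rhobar|_{G_{K_v}}$ is reducible and is inert otherwise. By the case already treated, $\rhobar|_{G_{K_1}}$ has an automorphic lift of weight 0 and determinant $\epsilon^{-1}$. It therefore occurs, with trivial central character and at all small enough levels, on the quaternion algebra over $K_1$ ramified exactly at infinity.

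Let $w$ lie above a split place $v$. Arbitrarily small open subgroups of $\bG_w$ carry characters of order 2 given by ramified simple strata, and these occur only in supercuspidal representations \cite[\S\S 13--14]{BH06}. Such a character is trivial modulo 2. At a small level, the spaces of forms with this character and with the trivial character thus have the same reduction. So $\rhobar|_{G_{K_1}}$ has an automorphic lift of weight 0 that is supercuspidal at $w$. Its restriction to $K_{1,w} = K_v$ proves the claim.

Theorem \ref{thm_lifts}(2) now gives a lift of $\rhobar$ of weight 0 that is non-ordinary at every place above 2. It is potentially automorphic by Lemma \ref{lem_potential} and Theorem \ref{thm_ALT2}(3), and automorphic by Theorem \ref{thm_descent}. Hence $\rhobar$ is automorphic.
\end{proof}

\end{document}
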